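\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{tm}{Theorem}[section]
\newtheorem{lem}[tm]{Lemma}
\newtheorem{prop}[tm]{Proposition}
\newtheorem{asp}[tm]{Assumption}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\lessapprox}
\newcommand{\m}{\mathfrak m}
\newcommand{\Bu}{\mathfrak B}
\newcommand{\E}{\mathcal E}
\newcommand{\jp}[1]{\langle #1\rangle}

\title{Nonlinear Landau Damping for the Relativistic Vlasov--Maxwell System in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove nonlinear asymptotic stability of a spatially uniform plasma for the full relativistic Vlasov--Maxwell system on $\mathbb R^3$. The equilibrium is isotropic, decreasing and not too hot, and it has a power-law tail of high order. Relativistic kappa distributions are examples. The perturbation is small, smooth and compactly supported, with no symmetry. The solution is global, its electromagnetic field is integrable in time in $L^\infty$, and the particles scatter.
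\end{abstract}

\tableofcontents

\section{Introduction}

A collisionless one-component plasma in a uniform neutralizing background obeys the relativistic Vlasov--Maxwell system
\begin{equation}\label{rVM}
\left\{\begin{array}{l}
\partial_tF+v\cdot\nabla_xF+(E+v\times B)\cdot\nabla_pF=0,\\
\partial_tE=\nabla\times B-\int vF\,dp,\qquad \partial_tB=-\nabla\times E,\\
\nabla\cdot E=\int(F-\mu)\,dp,\qquad\nabla\cdot B=0,
\end{array}\right.
\end{equation}
where $\gamma=\sqrt{1+|p|^2}$ and $v=p/\gamma$. The isotropic profile $F=\mu(\gamma)$ with zero field is a steady state. The question that goes back to Landau \cite{L} is whether a small disturbance of it dies out.

For the electrostatic, non-relativistic model on the torus, Mouhot and Villani \cite{MV} showed that it does. On $\mathbb R^3$ this is known for screened interactions \cite{BMM,HNR1} and, without screening, near the Poisson equilibrium \cite{IPWW}. The Maxwellian is the subject of the recent preprint \cite{Max}.

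Relativity changes the problem. Young \cite{Y1} studied the linearized relativistic Vlasov--Poisson system as a first step toward a relativistic Mouhot--Villani theory. He proved decay of the modes above a critical wavenumber and argued that the modes below it should not decay rapidly. His nonlinear theorem \cite{Y2} concerns tori that carry no such modes. These modes are undamped Langmuir waves, and the critical wavenumber is now called the survival threshold \cite{N1}; see also \cite{LNX}. Han-Kwan, Nguyen and Rousset \cite{HNR2} developed the linear theory of \eqref{rVM}. Nguyen \cite{N2} proved nonlinear stability for a Vlasov--Klein--Gordon model, whose waves all have phase velocity above the particle speeds, and recorded the problem for \eqref{rVM} as open. These two papers are the closest to ours. Decay for \eqref{rVM} has been known near vacuum \cite{GS,W,B}, and large-data global regularity without a background is the subject of \cite{O}. We know of no earlier nonlinear asymptotic stability theorem for a non-zero uniform equilibrium of \eqref{rVM}.

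There are three obstacles.
\begin{enumerate}
\item Light waves and Langmuir waves have space-time resonances, as in the Euler--Maxwell system. We use angular regularity and the idea of separating resonances \cite{GM}.
\item A magnetic mode is damped only at the rate $|k|^3$, so we need precise low-frequency bounds on the current.
\item Langmuir waves just beyond the threshold survive for arbitrarily long times and resonate with particles. At time $t$ they transfer momentum $t^{-1}$, which is exactly critical for the formation of caustics.
\end{enumerate}
Two facts overcome the third obstacle. For a power-law tail, the resonant particles have a Lorentz factor that is a positive power of $t$, and their inertia breaks the criticality. Also, each trajectory resonates only once with the main part of the wave, which gains a further factor $t^{-1/2}$.

Section 2 states the theorem, and Section 3 collects facts about integrals along lines. Sections 4, 5 and 6 treat the field, the particles and the nonlinear current. Section 7 completes the proof. The Appendix contains the computations for the dispersion functions.

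\section{Basic Setup and Statement of Results}

\subsection{Assumptions and Results}

Put $d\varpi=-\mu'(\gamma)\,dp$.

\begin{asp}\label{asp}
The function $\mu$ is smooth and positive on $[1,\infty)$. For some $n$ it satisfies $-\mu'\ge c\gamma^{-n-1}$ and $|\mu^{(i)}|\le C_i\gamma^{-n-i}$ for all $i\geq 0$. Moreover
\begin{equation}\label{cool}
\int\frac{v_1^4}{(1-v_1^2)^2}\,d\varpi<\int v_1^2\,d\varpi .
\end{equation}
\end{asp}

\begin{tm}\label{main}
There is an absolute constant $n_0$ with the following property. Let $\mu$ satisfy Assumption \ref{asp} with $n\ge n_0$, and let $r_0\ge1$. Then there are $N_1$ and $\varepsilon_0>0$ such that the following holds for $\varepsilon\le\varepsilon_0$. Suppose $(F_0-\mu,E_0,B_0)$ is smooth, is supported in $|x|,|p|\le r_0$, satisfies the constraints in \eqref{rVM}, and has $C^{N_1}$ norm at most $\varepsilon^2$. Then \eqref{rVM} has a global classical solution with these data, and $K=(E,B)$ satisfies, for $T\ge1$,
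\[
\|K(T)\|_{L^\infty}+\|K\|_{L^2([T,2T];L^\infty)}\ls\varepsilon T^{-0.55},\qquad
\|K\|_{L^4([T,2T]\times\mathbb R^3)}\ls\varepsilon T^{-1/2}.
\]
In particular $K\in L^1_tL^\infty_x$. Every characteristic $(X,P)$ has a limiting momentum, with $|P(t)-P_\infty|\ls\varepsilon\jp t^{-0.55}$. If $P_\infty\ne0$, then $X(t)-tv(P_\infty)$ converges.
\end{tm}

The $L^4$ rate is that of a free Klein--Gordon wave. The exponent $0.55$ is not meant to be sharp. Condition \eqref{cool} bounds the temperature and does not restrict the density. The theorem covers the kappa distributions $c(1+(\gamma-1)/\theta)^{-n}$ with $n\ge n_0$ and $\theta$ small. It also covers profiles that agree with a cool J\"uttner distribution on an arbitrarily large ball. It does not cover the J\"uttner distribution itself, for which the gain from inertia is only logarithmic.

\subsection{Conventions}

By scaling we take $\int v_1^2d\varpi=1$. Fourier modes are $e^{i(k\cdot x-\omega t)}$, and $\zeta=(\omega,k)$. The letters $R,S,T,L,\Lambda,\kappa$ denote dyadic numbers, and $P_\Lambda$ localizes to $|k|\sim\Lambda$. The \emph{slab} $T$ is $\{\jp t\sim T\}$. We write $\|\cdot\|_T$ for the $L^2_{t,x}$ norm on it. Norms $L^aL^b$ (time first) refer to the slab under discussion. We fix a smooth partition $1=\sum_{S\ge1}\varphi_S(t)$, with $\varphi_S$ supported in $[S/2,2S]$ for $S>1$. \emph{Negligible} means $O(T^{-20})$.

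\emph{Parameters.} Let $M=10^4$. An exponent $C$ is an absolute constant. We choose $C_0$ much larger than all such exponents, write $C'$ for exponents of size $CC_0$, and choose $n_0$ much larger still. Put
\[
m=n-2,\qquad\eta=\frac1{100m},\qquad\eta'=\eta^3,\qquad\beta=N^{-1/2},\qquad\delta=N^{-2},
\]
with $N$ large in terms of $n$, and take $N_1=5N^2$. With $C_1=C_1(\mu,r_0)$ large, put
\[
t_R=C_1R^{C_0},\qquad T_R=R^{m(1+4\eta)}.
\]
Then $R^C\ls T^{0.001}$ when $T\gtrsim t_R$, and we often absorb such factors in decimal exponents.

On the slab $T$, the sign $\la$ allows a loss $T^{C\beta}$. It also asserts that each further $x$-derivative, up to order $N/3$, costs at most $T^{C\beta}$.

\emph{Rotations.} We identify a tensor field $g$ with the family of its rotations $O^{-1}g(t,Ox,Op)$, $O\in SO(3)$. Thus $g$ takes values in $\mathcal A=H^2(SO(3))$, which is both a Hilbert space and a Banach algebra. Unless an estimate is called \emph{scalar}, $|g|$ is the $\mathcal A$-norm, equations are solved for each $O$, and test functions take values in the $\mathcal A$-module $\mathcal A^*$. For a field $g(x)$ the function $|g|$ is radial, so
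\begin{equation}\label{rad}
|x|\,|g(x)|\ls\|g\|_2^{1/2}\|\nabla g\|_2^{1/2},\qquad|x|^{1/2}|g(x)|\ls\|\nabla g\|_2 .
\end{equation}

\section{Integrals Along Lines}

For $\gamma\sim R$ we use $q=p/R$ and $V(q)=v(Rq)$. The derivatives of $V$ are bounded uniformly in $R$. A \emph{line} is $\ell=(x,q)$, with $\ell(t)=x+tV(q)$ and $d\ell=dx\,dq$. It is \emph{fast} if $R$ is so large that $|V|\ge0.99$. Let $\Bu_S$ be the set of lines with $|x|\ls S$.

We have $dq\ls R^2dv$. Hence, for $t\sim T\gtrsim S$ and $\alpha=S/T$,
\begin{equation}\label{disp}
|\{q:|x-tV|\ls S\}|\ls\min(\alpha^2,R^2\alpha^3),\qquad
\|g(x+\tau V)\|_{L^2_q}\ls R|\tau|^{-3/2}\|g\|_2 .
\end{equation}
With $I$ ranging over intervals in the slab, define
\[
\m^0[g](\ell)=\sup_I\Big|\int_Ig(t,\ell(t),q)\,dt\Big|,\qquad
\m[g]=\m^0[g]+\sup_{|I|\le1}\int_I|g|\,dt .
\]
The next lemma is a localized form of velocity averaging \cite{GLPS}.

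\begin{lem}\label{avg}
Let $g(t,x)$ be supported in the slab $T$ and have frequency $|k|\sim\kappa$. Up to powers of $\log(2+T+\kappa)$,
\[
\|\m^0[g]\|_{L^2(\Bu_S)}\ls\mathfrak N\|g\|_T,\qquad
\mathfrak N=\min\big(\kappa^{-1/2},\,R\alpha\kappa^{-1/2},\,R\alpha S^{1/2},\,\jp{\kappa T}^{1/2}\alpha S^{1/2}\big).
\]
The last two bounds need only $|k|\ls\kappa$. On fast lines, with $\nabla_\perp$ the gradient orthogonal to $V$,
\begin{equation}\label{aniso}
\|\m^0[\nabla_\perp g]\|_{L^2(\Bu_S)}\ls\min(\alpha^{1/2},R\alpha)\,\kappa^{1/2}\|g\|_T .
\end{equation}
The same bounds hold for $\m$ with an extra factor $\jp\kappa$. For any $g$,
\begin{equation}\label{dt}
\|\m[\partial_{t,x}g]\|_{L^2(\Bu_S)}\ls\min(1,R\alpha)(\|g\|_T+\|\partial_{t,x}g\|_T).
\end{equation}
\end{lem}

\begin{proof}
The Fourier transform of $\int g(t,x+tV)dt$ is $\hat g(k\cdot V,k)$. The image of $dq$ under $q\mapsto k\cdot V/|k|$ has bounded density. If $V$ is confined to a ball of radius $\alpha$, the density is $O(R^2\alpha^2)$. For fast lines it is also $O(\alpha/\sin\angle(k,V))$. The lines of $\Bu_S$ with velocity in such a ball stay in a tube of width $O(S)$, and these tubes have bounded overlap. If $\kappa S\ge1$, cutting $g$ smoothly to the tubes preserves its frequency up to rapidly decreasing tails. Plancherel's theorem then gives the first two bounds and \eqref{aniso} for a fixed $I$.

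Cauchy--Schwarz in $t$ and \eqref{disp} give the constant $\alpha S^{1/2}\min(R,\alpha^{-1/2})$. This proves the third bound and covers $\kappa S\le1$. If $|k|\ls\kappa$, we may first average the measure in \eqref{disp} over balls of radius $1/\kappa$. The average is $O(\alpha^3\jp{\kappa T})$, which gives the fourth bound.

To take the supremum over $I$, write $I$ as a union of at most two dyadic intervals of each length, and two remainders of length at most $\jp\kappa^{-1}$. Square-sum at each length, and use Cauchy--Schwarz on the remainders and on the second term of $\m$. Finally, \eqref{dt} follows from $\partial_t=(\partial_t+V\cdot\nabla)-V\cdot\nabla$ and the Sobolev inequality on each line.
\end{proof}

The \emph{dyadic decomposition} of $\{s<t\}$ consists of boxes $I\times I'$, where $I$ and $I'$ are the two halves of a dyadic interval, and of unit triangles along the diagonal. Applying Cauchy--Schwarz at each length gives the following principle. Up to logarithms,
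\begin{equation}\label{tri}
\int d\ell\iint_{s<t}b_1(s,\ell)\,g(s,\ell(s))\;b_2(t,\ell)\,w(t,\ell(t))\,ds\,dt
\end{equation}
is bounded by the product of the bounds of Lemma \ref{avg} for $g$ and $w$, times $\sup_\ell\|b_1\|_{BV}\|b_2\|_{BV}$. Here $\|\cdot\|_{BV}$ includes the supremum.

\begin{lem}\label{comp}
For $\mathcal A$-valued functions $Y$ and $b$ of $t$, with $Y$ real,
\[
\Big|\int_Ib\,g(t,\ell(t)+Y(t))\,dt\Big|\ls\|b\|_{BV}\jp{\|Y\|_{BV}}^C\int\m^0[(1-\Delta)^4g](\ell+y)\jp y^{-M}dy .
\]
\end{lem}

\begin{proof}
Write $g(\ell+Y)=\int\mathsf G(Y-y)\,(1-\Delta)^4g(\ell+y)\,dy$, where $\mathsf G$ is the Bessel kernel, and integrate by parts in $t$.
\end{proof}

We always evaluate fields on curved paths by this formula. We suppress the average over $y$ and the fixed number of extra derivatives, since the sign $\la$ allows for both.

\section{The Field}

\subsection{Linear Response}

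Let $D=\partial_t+v\cdot\nabla_x$, let $\mathbf K=(E+v\times B)\cdot\nabla_p$, and let $f^{\rm lin}=-D^{-1}\mathbf K\mu$, where $D^{-1}$ integrates from $t=-\infty$. For a conserved charge and current $J=(\rho,j)$, let $K=\mathcal GJ$ be the causal solution of Maxwell's equations whose sources are $J$ plus the moments of $f^{\rm lin}$. The energy $\iint|f^{\rm lin}|^2/|\mu'|+\int|K|^2$ gives
\begin{equation}\label{energy}
\|K(t)\|_2\ls\int_{-\infty}^t\|j\|_2\,ds .
\end{equation}
Splitting vectors along and across $k$, we find
\[
\hat E_\parallel=\frac{\hat j_\parallel}{i\omega D_\parallel}=\frac{k\hat\rho+\omega\hat j_\parallel}{i|\zeta|^2D_\parallel},\qquad
\hat E_\perp=\frac{i\omega\hat j_\perp}{D_\perp},\qquad
\hat B=\frac{ik\times\hat j}{D_\perp},
\]
where, as boundary values from $\operatorname{Im}\omega>0$,
\[
D_\parallel=1-\int\frac{v_1\,d\varpi}{|k|(\omega-|k|v_1)},\qquad
D_\perp=|k|^2-\omega^2+\mathsf M,\qquad\mathsf M=\int\frac{\omega v_2^2\,d\varpi}{\omega-|k|v_1}.
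\]
The spectral picture below is essentially that of \cite{N1,HNR2}. The Appendix proves the form we need.

\begin{lem}\label{lin}
\begin{enumerate}
\item[(a)] The functions $|\zeta|^2(D_\parallel-1)$ and $\mathsf M$ are homogeneous of degree zero and of class $C^{2M}$ for $\zeta\ne0$. The first never vanishes. The second vanishes only at $\omega=0$, and $\mathsf M=-ic\,\omega/|k|+O(\omega^2/|k|^2)$ with $c>0$.
\item[(b)] The real zeros $\zeta\neq0$ of $D_\perp$ are $\omega=\pm\omega_\perp(|k|)$, and $1\le\omega_\perp^2-|k|^2\le3/2$. Those of $D_\parallel$ are $\omega=\pm\omega_\parallel(|k|)$ with $|k|\le\kappa_0$. We have $\omega_\parallel\ge\max(1,|k|)$, and $\omega_\parallel=|k|$ only at $\kappa_0$. Both branches have positive definite Hessian in $k$, with a polynomial lower bound at infinity.
\item[(c)] There is $\kappa_1>\kappa_0$ such that, for $|k|\le\kappa_1$ and $\omega>0$, $D_\parallel$ is a non-vanishing $C^{2M}$ multiple of $\omega-\omega_\parallel(k)+i\Gamma(k)$. Here $\omega_\parallel\in C^{2M}$, $\Gamma\sim(|k|-\kappa_0)_+^{m/2}$, and $|\nabla^i\Gamma|\ls(|k|-\kappa_0)_+^{m/2-i}$ for $i\le 2M$.
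\item[(d)] For $|k|\le\kappa_1$ we have $\omega_\parallel<\sqrt2$ and $\omega_\parallel'<1/2$. If $\omega_\perp'\le1/2$, then $\omega_\perp\le\sqrt2$.
\end{enumerate}
\end{lem}

Let $\Pi_\perp$ be a smooth function of $\omega^2-|k|^2$, supported in $[0.9,2]$ and equal to $1$ near $[1,3/2]$. Let $\Pi_\parallel$ be a smooth radial cutoff, even in $\omega$ and supported in $\{0.9\le|\omega|\le1.5,\ |k|<\kappa_1\}$. We take it equal to $1$ near the zeros of $D_\parallel$, and equal to $\Pi_\perp$ for small $k$. The \emph{wave part} of the field is $u=\Pi_\parallel K_\parallel+\Pi_\perp K_\perp$. We write
\[
u=2\operatorname{Re}(u_1+u_2+u_3),\qquad\hat u_i=\mathsf P_i(k)\frac{b_i(\zeta)\hat j}{\omega-z_i(k)} .
\]
Here $u_1$ is longitudinal, with $z_1=\omega_\parallel-i\Gamma$. The parts $u_2$ and $u_3$ are transverse, with $z_2=z_3=\omega_\perp$, and have $|k|\le1/2$ and $|k|\ge1/4$ respectively. The symbols $b_i$ are $C^{2M}$ and supported in $\omega>0$, and the $\mathsf P_i$ are the projections along or across $k$. Put $\omega_i=\operatorname{Re}z_i$.

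Let $B^s$ be the part of $B$ in the region $|\omega|\le|k|\le c$, cut off smoothly. Define $e$ by
\[
K=u+e+B^s .
\]

\subsection{The Iteration}

We place the data at time $t_0=2r_0+3$. Choose $A_0$ supported in $|x|\le2r_0$ with $\nabla\times A_0=B_0$. For $t<t_0$ we prescribe the field with vector potential $\chi(t)(A_0-(t-t_0)E_0)$, where $\chi$ vanishes for $t\le t_0-1$ and equals $1$ near $t_0$. This field is $\mathcal GJ_{\rm in}$ for a smooth $J_{\rm in}=O(\varepsilon^2)$.

Let $J_\kappa$ be the part of $J$ with $|k|\sim\kappa\ls c$ and $|\omega|\ls c$. Put $\varsigma_1=\varsigma_2=1$ and $\varsigma_3=0.6$. We call a conserved $J$ \emph{admissible} if it equals $J_{\rm in}$ for $t<t_0$, is supported in $|x|\le t-1$, and satisfies on every slab
\begin{gather}
\|J\|_T\le\varepsilon T^{-0.99},\qquad\|J\|_{L^1L^\infty}\le\varepsilon T^{-1-\eta},\tag{H1}\\
\|J_\kappa\|_T\le\varepsilon T^{-1+\delta}\times
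\begin{cases}1,&\kappa\ge T^{-0.45},\\(\kappa T)^{1/2},&\kappa<T^{-0.45},\end{cases}\tag{H2}\\
\big\|(|\omega-z_i|+T^{-1})^{-1/2+\eta}\,\mathcal F(\varphi_T\,b_ij)\big\|_{L^2}\le\varepsilon T^{-\varsigma_i+\delta},\tag{H3}\\
\|P_\Lambda\mathcal GJ\|_T+\Lambda^{-1}\|P_\Lambda J\|_T\le\varepsilon T^{10}\Lambda^{-N}\quad(\Lambda\ge1,\ \text{scalar norms}).\tag{H4}
\end{gather}
Given an admissible $J$, let $F$ solve the Vlasov equation with field $K=\mathcal GJ$ and datum $F_0$. Define $J'=\int(1,v)(F-\mu-f^{\rm lin})\,dp$ for $t>t_0$, and $J'=J_{\rm in}$ for $t<t_0$. Gauss's law at $t_0$ shows that $J'$ is conserved. A fixed point of $J\mapsto J'$ solves \eqref{rVM}.

\begin{prop}\label{close}
If $\varepsilon$ is small and $J$ is admissible, then $J'$ is admissible.
\end{prop}

From now on $J$ is admissible, and we usually omit the factor $\varepsilon$ carried by each field. On the cone, a rotation derivative costs at most $T\nabla_x$. So (H4) makes the frequencies above $T^\beta$ negligible, together with $N/3$ derivatives. This justifies the assertion about derivatives in the sign $\la$.

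\subsection{The Non-Oscillating Field}

We say that $g$ has \emph{line size} $\sigma$ if $\|\m[g]\|_{L^2(\Bu_S)}\la\min(1,R\alpha)\sigma$ for all $S\ls T$.

\begin{lem}\label{slow}
On the slab $T$:
\begin{enumerate}
\item[(a)] $\|e\|_T\la T^{-0.99}$, $\||\nabla|^iB^s\|_T\la T^{-(1+i)/3}$ for $0\le i\le1$, and $\|B^s\|_{L^2L^\infty\cap L^\infty L^2}\la T^{-5/6}$.
\item[(b)] On every line, $\int(|e|+|V||B^s|)\,dt\ls T^{-1+3\delta}$. The bound improves to $\la T^{-1-\eta/3}$ if an $x$-derivative is applied, or if the integral is restricted to $|x|\gtrsim T$.
\item[(c)] $B^s=B^{\rm near}+B^{\rm far}$, where $B^{\rm near}$ is supported in $|x|\ls T^{0.56}$, $\|\nabla B^{\rm near}\|_{L^\infty L^2}\la T^{-7/6}$, and $\||\nabla|^{1/2}B^{\rm far}\|_T\la T^{-0.6}$.
\item[(d)] $e$ and $B^s$ have line sizes $T^{-0.8}$ and $T^{-1/6}$. In $|x|\gtrsim T$ we have $B^s=B^{\rm lo}+B^{\rm hi}$, with line sizes $T^{-1/2}$ and $T^{-0.6}$, and $\int|B^{\rm lo}|\,dt\la T^{-1.2}$ on every line.
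\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lin}(a), the symbol of $B^s$ has size $\kappa^2/\Omega$ where $|k|\sim\kappa$ and $\kappa^3+|\omega|\sim\Omega$. The kernel of this piece is $O(\kappa^5\jp{\kappa x}^{-M}\jp{\Omega t}^{-M})$. For $\kappa\ge T^{-1/3}$ let $B''_\kappa$ be the contribution of the source slabs $S\sim T$. Let $B'_\kappa$ be the rest of the frequency-$\kappa$ part. Young's inequality gives
\[
\|B''_\kappa\|_T\ls\kappa^{-1}T^{-1+\delta},\quad
\|B''_\kappa\|_{L^\infty L^2}\ls\kappa^{1/2}T^{-1+\delta},\quad
\|B''_\kappa\|_{L^1L^\infty}\ls\kappa^{-1}T^{-1-\eta}.
\]
On the slab $S$, (H1) and (H2) give $\|J_\kappa\|_{L^1L^2}\ls\min(\kappa^{1/2}S^\delta,S^{-0.49})$. They give $S^{-1/2+\delta}$ if $\kappa\ge S^{-0.45}$. Summing in $S$ and $\Omega$,
\[
\|B'_\kappa\|_{L^\infty L^2}\ls\kappa^2\jp{\kappa^3T}^{-5}\cdot\kappa^{1/2-3\delta}.
\]
Only slabs $S\gtrsim\varrho$ contribute to the region $|x|\gtrsim\varrho$, apart from tails carrying a factor $\jp{\kappa\varrho}^{-M/2}$. In that region the last factor may therefore be replaced by $\varrho^{-0.49}$, up to logarithms. If $\varrho\sim T$ and $\kappa\ge T^{-0.45}$, it may be replaced by $T^{-1/2+\delta}$.

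Let $B^{\rm near}$ be $\sum B'_\kappa$ cut off to $|x|\ls T^{0.56}$, and let $B^{\rm lo}$ collect the frequencies $\kappa\le T^{-1/4}$. All the claims about $B^s$ follow by summing in $\kappa$. We use Lemma \ref{avg} and the bound $|g|\ls\kappa^{3/2}\jp{\kappa x}^{-1}\|g\|_2$ at frequency $\kappa$, which comes from \eqref{rad}. For example, $\int|V||B'_\kappa|\,dt\ls\kappa^{3-3\delta}\jp{\kappa^3T}^{-5}\log (2T)$ and $\int|V||B''_\kappa|\,dt\ls\min(T^{-1+\delta},\kappa^{-1}T^{-1-\eta})$. In $|x|\gtrsim T$ both integrals are $\la\kappa T^{-1}$.

In the same frequency region write $\omega/D_\perp=\omega/\mathsf M-(|k|^2-\omega^2)\omega/(\mathsf MD_\perp)$. The second term produces a part of $e$ that obeys the bounds for $\nabla^2B^s$. The rest of $e$ is $\partial_{t,x}$ of multipliers applied to $J$. These multipliers are symbols of order zero near $\zeta=0$, have no other singularity, and grow at most polynomially in $k$. Their kernels are $O(|(t,x)|^{-4})$ at infinity, so they preserve (H1) in the sense of $\la$. Together with \eqref{dt}, this proves the claims about $e$.
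\end{proof}

\subsection{The Waves}

A \emph{packet} of level $L\le T$ and size $\sigma$ is a function $w=e^{-it\omega_i(-i\nabla)}f(t)$ on the slab $T$ with $\|(T\partial_t)^l\jp{x/L}^{M/4}f\|_2\ls\sigma$ for $l\le M/4$. Extend $\omega_1$ beyond $\kappa_1$ as a uniformly convex radial function. Let $k_i(y)$ be the inverse of $\nabla\omega_i$, and put
\[
\Psi_i(t,x)=t\,\omega_i(k_i(y))-x\cdot k_i(y),\qquad y=x/t .
\]
Then $\partial_t\Psi_i=\omega_i(k_i(y))$ and $\nabla\Psi_i=-k_i(y)$. For $i=3$ we always decompose in dyadic frequencies $\Lambda$. The constants below are polynomial in $\Lambda$, and (H4) makes the sum over $\Lambda$ harmless.

\begin{lem}\label{wave}
On the slab $T$, $u_i$ is a sum of the following pieces.
\begin{itemize}
\item A \emph{young} part, whose size (its $L^\infty L^2$ norm) is $\la T^{-\varsigma_i+\eta}$.
\item For each $L\le T$, a packet of level $L$ and size $L^{-\varsigma_i+\eta+C\beta}$.
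\item For $i=1$ and $L\ls T^{2/m}$, a packet of level $L$, size $L^{-1/2}$ and frequency near $\kappa_0$.
\end{itemize}
A piece $w$ of size $\sigma$ satisfies $\|\jp x^{1/2}w\|_{L^2L^\infty}\la\sigma$. If $i=3$, also $\|\jp x^{-1/2}w\|_T\la\sigma$. A packet has the form
\begin{equation}\label{wkb}
w=e^{-i\Psi_i}a+O_{L^\infty L^2}\big((L/T)^{M/4}\sigma\big),\qquad
\|\partial_{t,x}^la\|_{L^\infty L^2}\ls(L/T)^l\sigma\quad(l\le M/4),
\end{equation}
where $a$ is supported where $x/t$ is near the group velocities of $w$.
\end{lem}

\begin{proof}
Let $u_{i,S}$ be the causal response to $\varphi_Sb_ij$. Shift the $\omega$-contour by $i/S$ and put $\tau=\omega-\omega_i(k)$. For $t\ls S$ this represents $u_{i,S}$ as $e^{t/S}\int e^{-it\tau}e^{-it\omega_i}f_\tau\,d\tau$. By (H3) and Cauchy--Schwarz, $\int\|f_\tau\|_2\,d\tau\ls S^{-\varsigma_i+\eta+\delta}$. For $t\ge4S$, $u_{i,S}$ is a free damped wave. On each later slab it has a similar representation, with a logarithmic loss.

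The two weighted bounds thus reduce to undamped free waves. For these they follow from \eqref{rad} on dyadic annuli and the local smoothing estimate
\[
\|e^{-it\omega_i}P_\kappa f\|_{L^2(\mathbb R\times\{|x|\le\varrho\})}\ls(\varrho/\omega_i'(\kappa))^{1/2}\|f\|_2,
\]
which is Plancherel's theorem in $t$ combined with the trace lemma on spheres.

The terms with $S\sim T$ are young. Let $S\ll T$. Before $\mathsf P_i$ is applied, $u_{i,S}(4S)$ is concentrated in $|x|\ls S$, with tails $O(S^C|x|^{-M})$. Two multipliers may fail to be smooth at scale $1/S$.

The first is $\mathsf P_i$, at $k=0$. We cut to $|k|\sim1/L\le1/S$. Bernstein's inequality gains $(S/L)^{3/2}$, and we count $|k|\ls1/T$ as young.

The second is $e^{-(t-4S)\Gamma}$. We cut to $||k|-\kappa_0|\sim1/L\le1/S$, stopping at $L\sim T^{2/m}$. On each shell a derivative of the multiplier costs $L$, by Lemma \ref{lin}(c), and the trace lemma gains $(S/L)^{1/2}$. Summing in $S$ gives the stated sizes.

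For \eqref{wkb}, substitute $k=k_i(y)+\xi$. Then $e^{i\Psi_i}w=\int e^{-it\phi(y,\xi)}\hat f(k_i(y)+\xi)\,d\xi$, where $\phi=O(|\xi|^2)$ is strictly convex in $\xi$. Both $\phi$ and $\partial_y\phi$ are smooth combinations of $\nabla_\xi\phi$. After an integration by parts, $\partial_y$ and $t\partial_t$ therefore produce integrals of the same type, with one more derivative on $\hat f$. Expanding the amplitudes in Fourier series in $y$ and using Plancherel's theorem bounds them. Away from the group velocities the phase is non-stationary.
\end{proof}

By \eqref{rad} and the Gagliardo--Nirenberg inequality, a packet satisfies
\begin{equation}\label{pt}
|w|\ls(L/T)^{3/2}\sigma,\quad\|w\|_{L^4_x}\ls(L/T)^{3/4}\sigma,\quad|x|^{1/2}|w|\ls(L/T)\sigma .
\end{equation}
If its frequency is $\gtrsim1$, then $|x|\sim T$ on the support of $a$, and
\begin{equation}\label{pt2}
|\partial^la|\ls(L/T)^l\,T^{-3/2}L^{1/2}\sigma .
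\end{equation}
We use \eqref{pt} for the packets of the second kind with $i\le2$ and $L\le T^{0.6}$. We use \eqref{pt2} for those of the third kind, and for $i=3$ with $L\le T^{0.99}$. All these have $\|w\|_{L^2L^\infty}\la T^{-0.69}$. The remaining pieces have $\|\jp x^{1/2}w\|_{L^2L^\infty}+\|w\|_{L^\infty L^2}\la T^{-0.59}$. Summing gives
\begin{equation}\label{un}
\|u\|_{L^4L^4}\ls T^{-1/2},\qquad\|u\|_{L^2L^\infty}\la T^{-0.59},\qquad\|\jp x^{1/2}u\|_{L^2L^\infty}\la T^{-0.49}.
\end{equation}
The first bound has no loss, even with a fixed number of derivatives, because the sum over $L$ converges geometrically.

Hardy's inequality gives $\|\jp x^{-1/2}B^s\|_T\la T^{-1/2}$. Let $u^{>b}$ collect the young parts and the packets with $L>T^b$, where $b\ge0.7$. H\"older's inequality gives
\begin{equation}\label{prod}
\|uB^s\|_{L^1L^2}\la T^{-1.02},\qquad\|u\,u^{>b}\|_{L^1L^2}\la T^{\eta}\big(T^{-0.09-b}+T^{-0.49-0.6b}\big).
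\end{equation}
These product bounds persist when either factor is convolved with a kernel that is $O(\jp{t,x}^{-M/2})$. We call such a convolution an \emph{average} of the factor.

\subsection{The Resonant Waves}

Let $\chi(s)=1$ for $s\le c$ and $\chi(s)=0$ for $s\ge2c$, with $c$ small. Let $\chi_R(\zeta)$ equal $\chi(R^2(|k|-\kappa_0))\,\chi(R^2|\omega-\omega_1|)$ for $|k|\ge1/2$ and $1$ for $|k|\le1/4$, with smooth interpolation. Put
\[
r=2\operatorname{Re}\,(1-\chi_R)u_1 .
\]
On the spectrum of $u-r$ we have $|\omega-k\cdot v|\gtrsim R^{-2}\jp k$ for $\gamma\sim R$. We define $r_*$ in the same way, using a fixed cutoff supported in $|\omega|>|k|$ in place of $\chi_R$.

Along a fast line put $\nu(t)=\frac d{dt}\Psi_1(t,\ell(t))=\omega_1(k_1(y))-k_1(y)\cdot V$. On the interval where $|y|\le1/2$,
\[
-\nu'=t^{-1}(V-y)\cdot\nabla k_1(y)(V-y)\sim1/t .
\]
So $\nu$ has at most one zero there, the \emph{resonance time} $s_*(\ell)$. On the support of the amplitude of a Langmuir packet, $|\nu|\sim|t-s_*|/T$. If there is no zero, we put $s_*=\infty$, and then $|\nu|\gtrsim1$ there. At $t=s_*$ we have $|k_1|\ge1$ and $x\cdot V>0$. Hence
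\begin{equation}\label{out}
|\ell(t)|\gtrsim t\qquad\text{for }t\ge s_* .
\end{equation}

\begin{lem}\label{res}
Let $T\gtrsim t_R$ and $\bar T=\min(T,R^m)$. Up to negligible terms, $r$ is a sum of packets of frequency $\sim1$ and a young part $r^y$. The packets are as in Lemma \ref{wave}, with those of the third kind extending to $L\ls\max(R^2,T^{2/m})$, and their sizes gain a factor $e^{-cT/R^m}$. Moreover
\[
\|r^y\|_T\la\bar T^{1/2+\eta}/T,\qquad\|r^y\|_{L^\infty L^2}\la\bar T^{\eta}/T,\qquad\|r\|_{L^1L^\infty}\ls R^{Cm}T^{-1-\eta}.
\]
On fast lines, $\m[r]\la\bar T^\eta/T$ and $\int|r|\,dt\la T^{-1/2}$. The packets with $L\le T^{0.9}$ contribute $\la e^{-cT/R^m}/T$ to $\m[r]$. For all $T$, $\m[r_*]\la T^{-1+\eta}$ on fast lines.
\end{lem}

\begin{proof}
Where $\chi_R\ne1$ we have $|\omega-z_1|\gtrsim R^{-m}$. So (H3) gives the bounds for $r^y$, and (H1) gives the $L^1L^\infty$ bound. On the free waves with $S\ll T$, the multiplier $1-\chi_R$ acts as $1-\chi(R^2(|k|-\kappa_0))$, up to negligible terms. There $\Gamma\gtrsim R^{-m}$, and the decomposition into shells applies as before.

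For a packet, put $L'=\max(L,T^{1/2})$. Use \eqref{pt2} on $|t-s_*|\le L'$, and integrate by parts twice elsewhere. This gives $\m[e^{-i\Psi_1}a]\ls L'T^{-3/2}L^{1/2}\sigma$. For the young part and the errors in \eqref{wkb}, \eqref{rad} gives $\int|w|\,dt\la\|w\|_{L^\infty L^2}$.
\end{proof}

\section{The Particles}

\subsection{Oscillation-Center Coordinates}

A dyadic partition in $\gamma$ at time $t_0$ splits $\mu=\sum\mu_R$ and $F=\sum F_R$. Each $F_R$ solves the Vlasov equation. It stays in $\gamma\sim R$, because $\int\|K\|_\infty dt\ls\varepsilon$. Put $f_R=F_R-\mu_R$, $f_R^{\rm lin}=-D^{-1}\mathbf K\mu_R$, and $\rho_\psi[f]=\int\psi(q)f\,dp$.

We remove the non-resonant waves by the oscillation-center transformation of plasma physics \cite{De}. Write $u-r=(-\partial_tA,\nabla\times A)$ and $\mathfrak s=D^{-1}(v\cdot A)$, where the inverses are now Fourier multipliers. Put
\[
\Xi=\xi\cdot\nabla_x+\pi\cdot\nabla_p,\qquad\xi=-\nabla_p\mathfrak s,\qquad\pi=\nabla_x\mathfrak s-A .
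\]
Then $D\xi=v'\pi$, where $v'=\nabla_pv$, and $D\pi$ is the Lorentz force of $u-r$. So $[D,\Xi]$ is the force field of $u-r$. Expanding in Fourier series in $q$, we see that $\Xi$ is a sum of averages of $u$ and its derivatives, with total weight $R^C$.

For $t\le t_R$ we use $r_*$ in place of $r$, and then there is no factor $R^C$. We interpolate between the two pairs $(\mathfrak s,A)$ on $[t_R,2t_R]$, and cut them off between $|x|=2t$, where they are already negligible, and $|x|=3t$. The field $\Xi$ remains divergence free. Let $\Phi_t$ be its time-one flow. Then $G=F_R\circ\Phi$ solves $(D+h)G=0$, where
\[
D+h=e^{\operatorname{ad}\Xi}(D+\mathbf K),\qquad h^{(1)}=\mathbf K-[D,\Xi],\qquad h^{(2)}=\big[\Xi,\mathbf K-\tfrac12[D,\Xi]\big],
\]
and $h^{(3)}=h-h^{(1)}-h^{(2)}$ is cubic. The field $h=h_x\cdot\nabla_x+h_q\cdot\nabla_q$ is divergence free and supported in $|x|\le3t$. For $t\ge2t_R$, $Rh^{(1)}_q$ is the Lorentz force of $r+e+B^s$, up to negligible terms.

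\begin{lem}\label{nf}
For $T\gtrsim t_R$, also with a fixed number of derivatives,
\[
\|h^{(2)}\|_T+\|h^{(3)}\|_T\ls R^CT^{-1},\quad\|h^{(2)}\|_{L^1L^\infty}\la T^{-1.1},\quad\|h^{(3)}\|_{L^1L^2}\la T^{-1.56}.
\]
For $t\ge2t_R$ we have $h^{(2)}_q=\operatorname{div}_{t,x}\Theta$ up to negligible terms, where $\Theta$ obeys the bounds for $h^{(2)}$. For all $T$ and $R$,
\begin{equation}\label{h}
\begin{gathered}
\m[h_q]\ls T^{-1+3\delta},\qquad\m[\nabla_xh_q]\la T^{-1-2\eta'},\\
\|h_q\|_{L^1L^\infty}\la T^{-0.08},\qquad\|h_x\|_{L^1L^\infty}\la T^{-1.05}.
\end{gathered}
\end{equation}
The last two bounds also hold for a fixed number of $q$-derivatives. In $|x|\gtrsim T$, the second holds for $h_q$ itself.
\end{lem}

\begin{proof}
The product bounds follow from \eqref{un} and Lemma \ref{slow}(a).

For the divergence form, let $(E',B')$ be any field with non-resonant spectrum that satisfies the homogeneous Maxwell equations. Its force is $\mathsf F'=D\pi'$, and $\nabla\times\mathsf F'=-DB'$. Modulo space-time divergences, the $p$-component of its bracket with $\Xi$ is
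\[
\xi\cdot\nabla\mathsf F'+D\xi\times B'-\mathsf F'\cdot\nabla_p\pi
\equiv\xi_l\nabla D\pi'_l+\pi'\cdot D\nabla_p\pi
\equiv-\nabla(v'\pi\cdot\pi')\equiv0 .
\]
This handles $[D,\Xi]$ and the part of $K$ whose frequency is within $cR^{-2}$ of the spectrum of $\Xi$. The product of $\Xi$ with the rest of $K$ has $|\zeta|\gtrsim R^{-2}$, so it is a divergence at a cost $R^C$.

In \eqref{h}, Lemma \ref{slow} handles $e$ and $B^s$. The derivative of the time cutoff contributes $T^{-1.08}$ in $L^1L^\infty$. By Lemma \ref{res},
\[
T\m[r]/R\la\min(R^{-0.99},R^{Cm}T^{-\eta})\le T^{-2\eta'} .
\]
For $T\ls t_R$ we have $T\m[r_*]/R\la T^{\eta-1/C_0}$.
\end{proof}

\subsection{Characteristics}

We write $Z=(X,Q)$ for the characteristics of $D+h$.

\begin{lem}\label{flow}
The following scalar bounds hold.
\begin{enumerate}
\item[(a)] On the slab $T$, $Q$ varies by $O(T^{-1+3\delta})$, and $X$ differs from a tangent line by $O(T^{3\delta})$ in $BV$.
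\item[(b)] For $s\ls t$, the first derivatives of $(X(s),sQ(s))$ with respect to $(X(t),tQ(t))$ are bounded. Those of order $l\le N/9$ are $O(t^{C\beta l})$.
\item[(c)] If $K$ is mollified in $x$ at scale $1/\lambda\le1$, the derivatives of order $l$ with respect to $X(t)$ are $O_l(\lambda^{l-1})$ for every $l\geq1$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $Y=X-\ell$. Taylor's formula and Lemma \ref{comp} give
\[
\Big|\int_Ih_q(Z)\,dt\Big|\ls\m[h_q]+\jp{\|Y\|_{BV}}^C\m[\nabla_xh_q]+\varepsilon T^{-0.07}\sup|Q-q| .
\]
A continuity argument gives (a). In the linearized equation the same estimate gives
\[
s^{1+\eta'}|\partial Q(s)-\partial Q(t)|\ls\varepsilon\big(\|\partial X\|_{BV}+\sup_\tau\tau|\partial Q(\tau)|\big).
\]
Integrating in $s$ to recover $\partial X$ closes the first-order bound.

Higher derivatives solve the same linear equation, with sources given by the chain rule, and are bounded by induction. In (c), all but a fixed number of $x$-derivatives on each field are put on the mollifier. A $p$-derivative of $h$ then comes with a derivative of the momentum, which carries a factor $s^{-0.9}$. For $s\ge t_R$ such a derivative costs at most $R^2$. For $s\le t_R$ it costs $O(1)$, because $|\partial_p^l(\gamma\omega-k\cdot p)|\ls|\gamma\omega-k\cdot p|$ when $|\omega|\ge|k|$.
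\end{proof}

The next lemma straightens the characteristics, in the spirit of \cite{BD,HNR1}.

\begin{lem}\label{chord}
Use coordinates $(x,v)$, and cut $h$ off outside the relevant velocities. Let $s\gtrsim t_R$, $t\ge s+1$, and $\ell(\tau)=x-(t-\tau)v$. There is a characteristic $(X,\mathsf V)$ that meets $\ell$ at the times $s$ and $t$, and $v\mapsto\mathsf V(t)$ is a diffeomorphism. The quantity
\[
\Delta=|\partial_v\mathsf V(t)-\mathrm{Id}|+R^C\big(|\mathsf V(t)-v|+|\mathsf V(s)-v|\big)
\]
is $O(\varepsilon)$. Summing over the slabs $S'$ that meet $[s,t]$,
\begin{equation}\label{Delta}
\Delta\ls\sum_{S'}S'^{\,C\beta}\Big(\min(t-s,S')\,\m[\nabla_xh_q]+R^C\int_{[s,t]\cap\{\tau\sim S'\}}|h|\,d\tau\Big).
\end{equation}
\end{lem}

\begin{proof}
Put $\mathcal I(\tau)=-\int_\tau^th_v$. The boundary value problem reads
\[
\mathsf V-v=\mathcal I-\frac1{t-s}\int_s^t(\mathcal I+h_x),\qquad Y(\tau)=\int_s^\tau(\mathsf V-v+h_x).
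\]
By the estimate in the last proof, this is a contraction for $\mathcal A$-valued paths in the norm $\sup_\tau\tau^{-3\delta}(\|Y\|_{BV[s,\tau]}+\tau|\mathsf V-v|)$.

Differentiating in $v$ gives $\|\partial_vX\|_{BV}\ls t-s$ and $|\partial_v\mathsf V(\tau)|\ls1+(t-s)/\tau$. The slab $S'$ therefore contributes
\[
(t-s)\,\m[\nabla_xh_q]+\Big(1+\frac{t-s}{S'}\Big)R^C\int|h|
\]
to $\partial_v\mathcal I(\tau)$, and it does so only for $\tau\ls S'$. Since $\mathcal I(t)=0$, averaging over $\tau$ gives \eqref{Delta}. By \eqref{h} the sum is $O(\varepsilon)$, so the map is a diffeomorphism.
\end{proof}

\subsection{High Frequencies}

Let $K^\lambda$ be the mollification of $K$ in $x$ at scale $1/\lambda$. We use a kernel supported in the unit ball whose moments of order $1,\dots,N+1$ vanish. Let $f_R^\lambda$ be the solution with field $K^\lambda$.

\begin{lem}\label{high}
For $1\le\lambda\le\Lambda$ and $l\le4N^2$, in scalar norms,
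\begin{align*}
\|P_\Lambda\rho_\psi[f_R-f_R^\lambda]\|_T&\ls\varepsilon R^{C'-m}T^{10+C\delta}\Lambda^{0.01}\lambda^{-N}\|\psi\|_{C^1},\\
\|P_\Lambda\rho_\psi[f_R^\lambda]\|_T&\ls\varepsilon R^{C'-m}T^5(\lambda/\Lambda)^l\|\psi\|_{C^{l+1}} .
\end{align*}
The same bounds hold for $f_R^{\rm lin}$.
\end{lem}

\begin{proof}
The second bound follows from Lemma \ref{flow}(c) after writing the moment in oscillation-center coordinates.

For the first, differentiate along the fields $K^\lambda+\theta(K-K^\lambda)$. They are superpositions of unit translates of $K$, so Lemma \ref{flow} applies to them. Tested against $w$, the derivative is
\[
-\int dz\iint_{s<t}(\mathbf K-\mathbf K^\lambda)F_R\,(s)\;(\psi w)(t)\,ds\,dt,
\]
where $z$ labels the true trajectories and $dz$ is Liouville measure.

Group the trajectories by the time $S_0$ at which they enter $|x|\le3t$. For $s\sim S\gtrsim S_0$, Lemma \ref{flow}(b) gives $|\nabla_pF_R|\ls R^{C-n}S/S_0$ and $|\nabla_xF_R|\ls R^{C-n}(1+S\|\nabla\Xi\|_\infty)/S_0$. Along a trajectory, $\frac d{ds}\nabla_pF_R=O(|\nabla_xF_R|+|B||\nabla_pF_R|)$. So $\nabla_pF_R$ has $BV$ norm $O(R^{C-n}S/S_0)$ on the slab.

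Let $g$ have frequency $\Lambda'\ge1$. Split the slab $S$ into $O(\Lambda'S^{3\delta})$ intervals on which $\int(\|\Xi\|_\infty+S^{-1+3\delta})\,dt\le1/\Lambda'$. On each interval, compare the trajectory with the line given by its initial position and oscillation-center momentum. The two differ by $O(1/\Lambda')$ in $BV$. This labelling has Jacobian $\sim1$, and the lines lie in $\Bu_{S_0S^{3\delta}}$.

Now apply Lemma \ref{comp}, rescaled by $\Lambda'$, and Lemma \ref{avg}. The gain $\Lambda'^{-1/2}$ pays for Cauchy--Schwarz over the intervals. So Lemma \ref{avg} holds along the true trajectories with constant $R^CS^{C\delta}S_0/S$, up to logarithms. For $\Lambda'<1$ there is an extra factor $\Lambda'^{-1/2}$, which the vanishing moments absorb.

Use this for $w$ and for each frequency of $K-K^\lambda$, as in \eqref{tri}. The factor $S_0/S$ cancels the $BV$ norm, and (H4) gives the claim. The linear case is the same, with straight lines.
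\end{proof}

\section{The Nonlinear Current}

Put $\rho_R=\rho_\psi[f_R-f_R^{\rm lin}]$ for $t>t_0$. Let $\Pi_c$ be a smooth cutoff to $\{0.8\le|\omega|\le1.6,\ 1/8\le|k|\le2\}$.

\begin{prop}\label{mom}
Up to a factor $\varepsilon^2\Lambda^C\|\psi\|_{C^C}$,
\begin{equation}\tag{M1}
\sum_RR^C\|P_{\le\Lambda}\rho_R\|_T\ls T^{-0.995},\qquad\sum_R\|P_{\le\Lambda}\rho_R\|_{L^1L^\infty}\ls T^{-1-2\eta}.
\end{equation}
For $\psi=1$ or $\psi=v$, up to a factor $\varepsilon^2\log^C(2T)$,
\begin{gather}
\sum_R\|(\rho_R)_\kappa\|_T\ls T^{-1}\times
\begin{cases}1,&\kappa\ge T^{-0.45},\\\jp{\kappa T}^{1/2},&\kappa<T^{-0.45},\end{cases}\tag{M2}\\
\sum_R\min(T,R^m)^{1/2-\eta}\|\Pi_c\rho_R\|_T\ls T^{-1}.\tag{M3}
\end{gather}
In (M2) the frequencies $|k|\ls1/T$ may be taken together.
\end{prop}

The proof occupies this section. Throughout, $w$ is a test function on the slab $T$ with frequency at most $\Lambda$.

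\subsection{Reduction}

Let $g=G-\mu_R$ and $g^{\rm lin}=f_R^{\rm lin}+\Xi\mu_R$. Then
\[
(D+h)g=-h\mu_R=:R^{-n-1}\E,\qquad Dg^{\rm lin}=-h^{(1)}\mu_R .
\]
Magnetic forces do no work. So the linear part of $\E$ is a smooth bounded function of $q$ times the electric part of $r+e$, up to negligible terms. Write
\[
g=g_0+R^{-n-1}\sum_{S\ge8t_R}g_S,\qquad(D+h)g_S=\varphi_S\E,
\]
where $g_0$ carries the data and the earlier sources. Split $g^{\rm lin}$ in the same way. The main terms are
\[
\rho_{R,S}=R^{-m}\int\psi\,\big(g_S-D^{-1}\varphi_S\E\big)\,dq .
\]
We first show that the rest of $\rho_R$ is $O(R^{C'-m}T^{-1}\log(2T)+T^{-1.55}1_{T\gtrsim t_R})$ in $\|\cdot\|_T$, and that its sum over $R$ is $O(T^{-1.03})$ in $L^1L^\infty$. This suffices for (M1)--(M3).

\emph{Early sources.} For $t\ls t_R$, Lemma \ref{flow}(b) and Duhamel's formula give $g_0=O(\varepsilon R^{C'-n})$ and $g_0-g_0^{\rm lin}=O(\varepsilon^2R^{C'-n})$, with a fixed number of derivatives. For later times, Lemma \ref{chord} and \eqref{disp} bound the moments of the difference by $\varepsilon^2R^{C'-m}T^{-3}$.

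\emph{Free response to the nonlinear sources.} For $b(q)$ smooth and compactly supported, the map $\Theta\mapsto\int b\,D^{-1}\partial_{t,x}\Theta\,dq$ is a smooth homogeneous multiplier of degree zero, with bounds $R^C$. This handles $\operatorname{div}(\varphi_S\Theta)$. The other sources, $\varphi_S'\Theta$ and $\varphi_Sh^{(3)}$, are $O(R^CS^{-3/2})$ in $L^1H^2$. By \eqref{disp} each contributes $R^{C-m}T^{-1}$ to $\|\cdot\|_T$, and at most $R^{C-m}T^{-1.4}$ to $L^1L^\infty$.

\emph{Change of variables.} Since $\Phi$ preserves volume,
\[
\langle\rho_R,w\rangle=\int\psi w\,(g-g^{\rm lin})+\int\Xi(\psi w)\,g+\int_0^1(1-\theta)\int\big(e^{\theta\Xi}\Xi^2(\psi w)\big)\,G\;d\theta .
\]
In the last term, Lemma \ref{chord} and $\int\|\E\|_\infty dt\ls1$ bound the integrals of $G$ against smooth weights by $R^{C'-m}$. So \eqref{un} applies. The middle term consists of averages of $u$ times moments of $g$. The moments of $f_R^{\rm lin}$ are smooth multipliers of degree $-1$ applied to $E$. The proof of Lemma \ref{slow} therefore gives
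\begin{equation}\label{linmom}
\rho_\psi[f_R^{\rm lin}]=R^{C-m}\big(\text{an average of }u+O_{\|\cdot\|_T}(T^{-0.66})\big),
\end{equation}
and \eqref{un} applies again. The moments of $g-g^{\rm lin}$ satisfy (M1), by the two preceding paragraphs and the estimates below. Multiplying them by $\|u\|_{L^\infty L^\infty}\la T^{-0.59}$ gives the term $T^{-1.55}$.

\subsection{Sources After the Resonant Waves Have Decayed}

Let $S\ge T_R$, and put $H=R^{m(1/2+\eta)}\le S^{1/2-\eta/2}$. On slabs $S'\gtrsim S$ the packets of $r$ are negligible. Hence
\[
\|r\|_{S'}\la H/S',\qquad\|Rh\|_{S'}\la S'^{-1/3},\qquad S\|\E\|_S\la H+S^{0.011}.
\]
Source times with $t-s\le1$ contribute $\la R^{C-m}S^{-0.58}\|\E\|_S$ in $L^2H^2$, by Duhamel's formula. For the others, Lemma \ref{chord} gives
\begin{equation}\label{ker}
|\rho_{R,S}(t,x)|\ls R^{-m}\iint\varphi_S|\E|(s,x-(t-s)V)\,\Delta\,dq\,ds .
\end{equation}
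We estimate the contribution of each slab $S'$ in \eqref{Delta} to $\|\rho_{R,S}\|_T$, as a multiple of $R^{-m}T^{-1}S\|\E\|_S$. Apply Cauchy--Schwarz in $q$, then \eqref{disp} to $\E$, then Young's inequality in time. The second term of \eqref{Delta} gives the factor $S'^{-0.3}$. The first gives
\[
S^{-1/2}S'\,\|\m[R\nabla_xh_q]\|_{L^2(\Bu_S)} .
\]
By Lemmas \ref{avg} and \ref{slow}, this factor is:
\begin{itemize}
\item $\la S^{-1/2}H\min(1,RS/S')$ for $r$;
\item $\la RS'^{-0.1}$ for $e$, $B^{\rm far}$ and the nonlinear terms;
\item $\la R(S/S')^{1/2}$ for $B^{\rm near}$.
\end{itemize}

The last bound suffices if $S\le S'^{0.95}$. Otherwise, bound $\m[\nabla B^{\rm near}]$ by $\int|\nabla B^{\rm near}|\,d\tau$, test against $w$, and parametrize lines by their position at time $\tau$. One of the lags $\tau-s$ and $t-\tau$ is at least $(t-s)/2$. Apply Cauchy--Schwarz in $q$, and use \eqref{disp} on the factor with that lag. The other factor, say $\phi$ with lag $\tau'$, satisfies
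\[
\int|\nabla B^{\rm near}(x)|\,\|\phi(x+\tau'V)\|_{L^2_q}\,dx\la RS'^{-7/6}\min\big(1,S'^{0.56}/|\tau'|\big)^{3/2}\|\phi\|_2 .
\]
Young's inequality now gives the factor $R^C(S'/S)S'^{1/2+0.56-7/6}\le S'^{-0.05}$. Altogether
\[
\|\rho_{R,S}\|_T\ls R^{-m}T^{-1}S^{C\beta}(H+S^{0.011})(S^{-1/2}H+S^{-0.02})\ls T^{-1}R^{-m(1/2-\eta)}S^{-\eta/3}.
\]
This sums to the $L^2$ bounds in (M1)--(M3).

For $L^1L^\infty$, first let $S\le T^{0.95}$. Then $\Delta\ls1$ gives $|\rho_{R,S}|\ls R^{2-m}T^{-3}\|\E\|_{L^1L^1}\ls T^{-3}S^{1.02}$. Now let $S\ge T^{0.95}$. Replace $\m$ by the integral of the absolute value, and apply \eqref{disp} to both factors in \eqref{ker}. This gives
\[
\|\rho_{R,S}\|_{L^1L^\infty}\la R^{C-m}\|\E\|_S\big(T^{1/2}(H/S+S^{-2/3})+S^{-1/3}\big)\ls T^{-1.05}.
\]

\subsection{Sources During the Resonance}\label{during}

Let $8t_R\le S<T_R$. By the choice of $C_1$, all lines are now fast. Also
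\[
R^{-m}\le S^{-1+4\eta},\qquad S^{6\eta+C\beta}\le R^{0.07}.
\]
Choose $S_1\sim S$ so that the lines meeting the support of $\varphi_S\E$ lie in $|x|\ge0.8t$ for $t\ge S_1/2$. In this subsection we switch $h$ off after $S_1$. Section \ref{later} restores it. We work on $I_S=[S/2,S_1]$, and move $s_*$ to the nearest point of $I_S$.

Along a line, write $g=c_g\delta_{s_*}+\xi_g'$, where
\[
c_g=\int_{I_S}g,\qquad\xi_g(t)=\int_{S/2}^tg\quad(t<s_*),\qquad\xi_g(t)=-\int_t^{S_1}g\quad(t>s_*).
\]
The distance of $g$ from a single impulse is measured by
\[
\theta[g]=\int(|\xi_g|+|g|)\,dt+S^{1/2}\m[g]\ls S\,\m[g].
\]
Let $\theta^+$ be the same quantity with $|\xi_g|$ integrated only over $t>s_*$. For a vector field, $\xi$ refers to its $q$-component, and $\m$ includes the integral of the absolute value of its $x$-component.

Let $r_0=2\operatorname{Re}(e^{-i\Psi_1}a)$ be the sum of the main terms in \eqref{wkb} for the packets of $r$ with $L\le S^{1/2}$. Let $h_0=R^{-1}r_0\cdot\nabla_q$, and let $\E_0$ be the corresponding part of $\varphi_S\E$. Put $h_1=h-h_0$ and $\E_1=\varphi_S\E-\E_0$. By \eqref{pt2} and Lemma \ref{res}, up to logarithms,
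\begin{equation}\label{amp}
|\partial^la|\ls S^{-(3+l)/2},\qquad\|a\|_{L^2_x}+S\|\partial a\|_{L^2_x}\ls Re^{-cS/R^m}.
\end{equation}

\begin{lem}\label{window}
On each line, $\m[\E_1]+\m[Rh_1]\la S^{-1+\eta}$, $\m[r_0]\la S^{-1}$, and $\theta[\E_0]+\theta^+[r_0]\la S^{-1/2}$. Moreover
\[
\|\theta[\E_1]\|_{L^2(\Bu_S)}+\|\theta^+[Rh_1]\|_{L^2(\Bu_S)}\la S^{1/2+\eta}.
\]
\end{lem}

\begin{proof}
Integration by parts and \eqref{amp} give, up to logarithms,
\begin{equation}\label{xi0}
|\xi_{r_0}|\ls S^{-1}\jp{S^{1/2}\nu}^{-1}.
\end{equation}
With Lemmas \ref{slow}, \ref{res} and \ref{nf}, this proves the pointwise claims.

Let $g=e^{-i\Psi_1}a_L$ come from a packet of level $L\ge S^{1/2}$ and size $\sigma$. For $|t-s_*|\le L$ use $|\xi_g|\le\m[g]$. Elsewhere one integration by parts gives
\[
|\xi_g|\ls\frac{|a_L|}{|\nu|}+\frac{S}{|t-s_*|}\,\m[e^{-i\Psi_1}Da_L]+\frac S{|t-s_*|^2}\,\m[g].
\]
The function $(|\nu|+L/S)^{-1}$ has integral $\la S$ in $t$, and integral $\la1$ in $q$ at fixed $(t,x)$. By Cauchy--Schwarz, the first term contributes $S\sigma$ to $\|\theta[g]\|_{L^2}$. Lemma \ref{avg} and \eqref{wkb} give $\|\m[g]\|\la S^{1/2}\sigma$ and $\|\m[e^{-i\Psi_1}Da_L]\|\la S^{-1/2}L\sigma$. Thus $\|\theta[g]\|\la S^{1/2}L\sigma\la S^{1/2+\eta}$.

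For the young part, the errors in \eqref{wkb}, $e$ and the nonlinear terms, use $\int|\xi_g|\le S\m[g]$ and Lemma \ref{avg}, with \eqref{dt} for $h^{(2)}_q$. By \eqref{out}, the term $\int|\xi|$ in $\theta^+[B^s]$ sees only $|x|\gtrsim S$, so Lemma \ref{slow}(d) applies.
\end{proof}

For a source $\mathcal S$ and a divergence-free field $\tilde h$ with characteristics $Z$, put
\[
\mathcal P(\mathcal S,\tilde h)=\int dz\iint_{s<t}\mathcal S(s,Z(s))\,(\psi w)(t,Z(t))\,ds\,dt .
\]
Then $\langle\rho_{R,S},w\rangle=R^{-m}[\mathcal P(\varphi_S\E,h)-\mathcal P(\varphi_S\E,0)]$.

\begin{lem}\label{first}
Let $\tilde h=\lambda_0h_0+\lambda_1h_1$ with $0\le\lambda_i\le1$. The derivative of $\mathcal P(\mathcal S,\cdot)$ at $\tilde h$ in the direction $\mathsf k$ is
\[
\la\int_{\Bu_S}\big(\theta[\mathcal S]\,\m[\mathsf k]+\m[\mathcal S]\,\theta^+[\mathsf k]\big)\,\m[w]\,d\ell .
\]
\end{lem}

\begin{proof}
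Use the dyadic decomposition of $\{s<t\le S_1\}$, averaged over translations of the grid, and add the box $I_S\times[S_1,\infty)$. On a box $I\times I'$ of side $\varrho$, label each trajectory by its tangent line at the right endpoint $t'$ of $I'$. On the added box take $t'=S_1$ and $\varrho=S$. By Liouville's theorem the box contributes $\int\mathsf A\mathsf B\,d\ell$, where $\mathsf A=\int_I\mathcal S(Z)$ and $\mathsf B=\int_{I'}(\psi w)(Z)$.

Along fast lines, $\m[\tilde h]\ls S^{-1}R^{-0.9}$, $\int|\tilde h|\ls S^{-1/2}$ and $\int|\nabla_q\tilde h|\ls S^{-0.9}$. In particular $|Q-q|\le S^{-1}$ and $|X'-V(q)|\ls S^{-1}+|\tilde h_x|$. We use the formula of Lemma \ref{comp} together with
\begin{equation}\label{ibp}
\Big|\int_Igb\Big|\le|c_g||b(s_*)|1_{s_*\in I}+\sum_{\partial I}|\xi_g||b|+\int_I|\xi_g||db| .
\end{equation}
Let a dot denote the derivative in the direction $\mathsf k$. The linearized equation gives
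\begin{multline*}
|\dot Q(t)|\la|\xi_{\mathsf k}(t)|+|\xi_{\mathsf k}(t')|+\m[\mathsf k]\,(1_{t\le s_*\le t'}+S^{-1})+S^{-1}\int_t^{t'}(|\xi_{\mathsf k}|+|\mathsf k|)\\
+S^{-1}R^{-0.9}\|\dot X\|_{BV[t,t']}+S^{-0.9}\sup|\dot Q| .
\end{multline*}
The last two terms can be absorbed. We obtain $|\dot Q|\la\m[\mathsf k]$ and
\[
\|\dot Z\|_{BV(I\cup I')}\la\mathsf D:=\varrho\,\m[\mathsf k]+\int_{I\cup I'}|\mathsf k| .
\]
If $s_*\in I$, we also obtain
\[
\|\dot Z\|_{BV[s_*,t']}\la\mathsf D^+:=\theta^+[\mathsf k]+\varrho|\xi_{\mathsf k}(t')| .
\]
Put
\[
b_I=\sum_{\partial I}|\xi_{\mathcal S}|+\varrho^{-1}\int_I(|\xi_{\mathcal S}|+|\mathcal S|)+\m[\mathcal S]\int_I|\tilde h_x|\ls\m[\mathcal S].
\]
Apply \eqref{ibp} to $\mathsf A$ and $\dot{\mathsf A}$, estimating the dependence on $Q$ by absolute values. Apply Lemma \ref{comp} to $\mathsf B$ and $\dot{\mathsf B}$. This gives
\[
|\dot{\mathsf A}\mathsf B|+|\mathsf A\dot{\mathsf B}|\la\Big(\m[\mathcal S]\,\mathsf D^+1_{s_*\in I}+\varrho\,b_I\,\m[\mathsf k]+\m[\mathcal S]\int_{I\cup I'}|\mathsf k|\Big)\m[w].
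\]
After averaging over the grid, $\sum_I\varrho b_I\ls\theta[\mathcal S]$ and $\mathsf D^+\ls\theta^+[\mathsf k]$ for each $\varrho$. There are $O(\log S)$ values of $\varrho$. The unit triangles contribute $\m[\mathsf k]\m[w]\int|\mathcal S|$.
\end{proof}

Apply Lemma \ref{first} with $(\mathcal S,\mathsf k)=(\E_1,h)$ and with $(\E_0,h_1)$. For $w$ of frequency $\kappa$, Lemma \ref{window} bounds both contributions by $R^{-1}S^{-1/2+2\eta+C\beta}\mathfrak N\|w\|_T$. It remains to study $\mathcal P(\lambda)=\mathcal P(\E_0,\lambda h_0)$.

\begin{lem}\label{second}
For $0\le\lambda\le1$, $|\mathcal P''(\lambda)|\ls R^{-2}S^{-1/2+C\beta}\mathfrak N\|w\|_T$, up to logarithms of $T$.
\end{lem}

\begin{proof}
Put $\vartheta=S^{-1/2}/R$, and split the integral smoothly at $t-s\sim S^{1/2}$.

For the short-range part, use windows of length $S^{1/2}$, with a label in each window. There $\|\partial_\lambda^iZ\|_{BV}\la\vartheta^i$ for $i=1,2$. So \eqref{tri} and Cauchy--Schwarz over the windows give $\vartheta^2\|\E_0\|_S\mathfrak N\|w\|_T$, and $\|\E_0\|_S\ls S^{1/2}$.

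For the long-range part, label at $S_1$ and use the time variable $d=(t-s_*)/S^{1/2}$. Writing the cutoff as the integral of its derivative, we express this part as $\iint\mathsf A(d)\mathsf B(d)\,dd\,d\ell$. Here $\mathsf A(d)$ is the integral of $\E_0(Z)$ against a bump of unit width just before $d$, and $\mathsf B(d)$ is the integral of $(\psi w)(Z)$ after $d$.

Put $Y=Z-\ell$, and let primes denote $\partial_d$. Integrating backward from $S_1$ with \eqref{xi0} and Lemma \ref{comp} gives, for $i=1,2$,
\[
\|\partial_\lambda^iY\|_{BV[d,\infty)}\la(\vartheta\jp d)^i,\qquad
|\partial_\lambda^iY'|+|\partial_\lambda^iY''|\la\vartheta(\vartheta\jp d)^{i-1}.
\]
The path $Y$ itself obeys the bounds with $i=1$, and $\vartheta\jp d\ls1/R$. Hence $|\partial_\lambda^i\mathsf B|\la(\vartheta\jp d)^i\m[w]$ for $i=0,1,2$.

On the bump, the phase of $\E_0$ has derivative $\gtrsim|d|$, and the amplitude is smooth at unit scale. So the bump times $S^{1/2}\E_0(\ell)$ equals $\phi''$ up to an error $\la S^{-1}\jp d^{-10}$, where $\phi$ is supported in the bump and $|\phi|\la S^{-1}\jp d^{-2}$. Two integrations by parts give
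\[
|\partial_\lambda^i\mathsf A|\la S^{-1}\jp d^{-3}(\vartheta\jp d)^i,\qquad i=0,1,2.
\]
Thus $\int|\partial_\lambda^2(\mathsf A\mathsf B)|\,dd\la S^{-1}\vartheta^2\m[w]$. Since $\Bu_S$ has measure $O(S^3)$, the claim follows.
\end{proof}

We have shown that $\rho_{R,S}=\rho'+\rho^0+\rho^\pm$, where
\begin{equation}\label{rho'}
\|P_\kappa\rho'\|_T\ls R^{-0.9}S^{-3/2}\mathfrak N
\end{equation}
up to logarithms, and $\langle\rho^0+\rho^\pm,w\rangle=R^{-m}\mathcal P'(0)$. In this quadratic term, $\rho^0$ collects the products of opposite phases and $\rho^\pm$ the products of equal phases. Up to negligible corrections, which we include in $\rho'$, they have time frequencies $|\omega|\le1/2$ and $|\omega|\ge1.9$ respectively. So $\rho^\pm$ matters only in (M1). Lemma \ref{first} and \eqref{dt} give $\|\rho^\pm\|_T\la R^{-m}S/T\le T^{-1+4\eta}$.

\begin{lem}\label{zero}
We have $\rho^0=R^{-m}\int\phi(t,\ell)\,dq$, where $\phi$ is supported in $\Bu_S$, is independent of $t$ for $t\ge S_1$, and satisfies $\|\phi(t)\|_{L^2}\ls S^{-1/2}e^{-cS/R^m}\log^CS$.
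\end{lem}

\begin{proof}
The quadratic distribution is $-D^{-1}(h_0D^{-1}\E_0)$. Its moments are double integrals over $s<\tau<t$ along lines, with a factor $1/R$ and phase $\pm(\Psi_1(s)-\Psi_1(\tau))$. For $t\le S_1$, integrate by parts in $q$. The only unbounded coefficient is then $(t-\tau)\nabla_x$, acting on the whole product. For $t\ge S_1$, compute $\nabla_q$ directly. The only unbounded coefficient is then $\tau-s$.

Since $\nu$ is strictly monotone, both $(t-\tau)(k_1(s)-k_1(\tau))$ and $\tau-s$ have the form $S(\nu(s)-\nu(\tau))b(s,\tau)$, with $b$ bounded and smooth at scale $S$. We integrate these terms by parts with $\partial_s+\partial_\tau$. There are no boundary terms, because this field is tangent to $s=\tau$ and the integrand vanishes at $\tau=t$.

Every term now has a bounded coefficient that is smooth at scale $S$, and we separate its variables by Fourier series. One amplitude obeys the first bound in \eqref{amp}. The other, $\tilde a$, is of the type $a$ or $S\partial a$. Integrate the first factor using \eqref{xi0}. Up to logarithms,
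\[
|\phi|\ls R^{-1}S^{-1}\Big(\m[e^{\pm i\Psi_1}\tilde a]+\int|\tilde a|\jp{S^{1/2}\nu}^{-1}dt\Big).
\]
As in Lemma \ref{window}, the bracket has $L^2$ norm at most $\|\tilde a\|_S\log^CS$. By \eqref{amp}, $\|\tilde a\|_S\ls S^{1/2}Re^{-cS/R^m}$.
\end{proof}

Since $\sum_RR^{-m}e^{-cS/R^m}\ls1/S$, the terms $\rho'$ and $\rho^0$ are bounded at frequency $\kappa$ by
\begin{equation}\label{tiers}
T^{-1}\min\big(R,\ \jp{\kappa T}^{1/2},\ R(\kappa S)^{-1/2}\big),
\end{equation}
with coefficients whose sum over $R$ and $S$ is at most a power of $\log(2T)$. This proves the $L^2$ part of (M1) and the second case of (M2).

After time $S_1$ the transport is free. By Lemma \ref{flow}(b), each $v$-derivative of the distribution at time $S_1$ costs $S^{1+C\beta}$. Integrating by parts $N/10$ times in $v$ shows that
\begin{equation}\label{mix}
P_\kappa\rho_{R,S}\ \text{is negligible when }\kappa\ls1\text{ and }\kappa T\ge ST^{C\beta}.
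\end{equation}
If $\kappa\ge T^{-0.45}$, then either \eqref{mix} applies or $\kappa S\ge R^2$. This proves the first case of (M2). In (M3), only $\rho'$ with $T\le S^{1+C\beta}$ remains, and \eqref{rho'} with $\mathfrak N\ls1$ suffices.

Finally, Lemma \ref{first} and $\theta\ls S\m$ give $|\langle\rho_{R,S},w\rangle|\ls S^{-2}R^{-0.9}\int_{\Bu_S}\m[w]\,d\ell$. By \eqref{disp},
\begin{equation}\label{Linf}
\|\rho_{R,S}\|_{L^1L^\infty}\ls T^{-1}R^{-0.9}\min(1,R^2S/T)\ls T^{-1}R^{-0.4}(S/T)^{1/4}.
\end{equation}
Since $R\ge S^{1/(m+1)}$, this sums to $O(T^{-1-2\eta})$.

\subsection{Later Deflections}\label{later}

We now restore $h$ on $[S',2S']$, for $S'=S_1,2S_1,\dots$ in turn. Let $\rho_{S'}$ be the resulting change in $\rho_{R,S}$. In this subsection $\alpha=S/S'$, $\bar T=\min(S',R^m)$, and $\la$ refers to $S'$.

The particles lie in $|x|\ge0.8t$. There the packets of $r$ reduce to the errors in \eqref{wkb}, so $r$ has line size $\bar T^{1/2+\eta}/S'$. Also $S'\m[h]\la\min(R^{-0.99},S'^{-2\eta'})$. So the total displacement is small and the particles stay in $\Bu_S$. As in Lemma \ref{flow}, $g_S(S')$ and its derivatives $\nabla_x$ and $S'^{-1}\nabla_q$ are $\la\m[\varphi_S\E]$. The change in the distribution is therefore $\la\mathcal Q:=\m[\varphi_S\E]\,S'\m[h]$.

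Pointwise, $R^{-m}\mathcal Q\ls S^{-2}R^{-0.9}S'^{-\eta'/100}$. Summing over $S'$ reproduces \eqref{Linf}. By Lemma \ref{slow}(d),
\[
R^{-m}\|\mathcal Q\|_{L^2}\la S^{-3/2}R^{0.07}\min(\alpha^{-1/2}/R,\alpha^{1/2})\le S^{-3/2}R^{-0.3}\alpha^{1/8}.
\]

\emph{The case $T\ge S'^{1+C\beta}$.} The transport is free, so \eqref{tiers} holds with summable coefficients. Also \eqref{mix} holds with $S'$ in place of $S$, which disposes of (M3). The only remaining case of (M2) has $T^{-0.45}\le\kappa\le R^2/S$ and $\kappa T\le S'T^{C\beta}$. Then $\alpha\le T^{-0.08}$, and $\alpha^{1/2}$ absorbs the factor $R$.

\emph{The case $S'\ls T\le S'^{1+C\beta}$.} Label the trajectories at time $S'$. The longitudinal eigenvalue of $\nabla_qV$ is $O(R^{-2})$. So Lemma \ref{comp} gives
\[
|\langle\rho_{S'},w\rangle|\la R^{-m}\int_{\Bu_S}\Big(\mathcal Q\,\big(\m[\nabla_\perp w]+R^{-2}\m[\nabla w]\big)+\m[\varphi_S\E]\,\m[w]\int|h|\Big)d\ell .
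\]
In the last term, $\|\int|h|\|_{L^2(\Bu_S)}\la\alpha^{3/2}S'^{1/6}$. By Lemma \ref{avg} this term is smaller than (M1)--(M3) require, by a factor $S^{-0.3}\alpha$.

By \eqref{aniso}, the first term contributes $R^{-m}\|\mathcal Q\|_{L^2}\min(\alpha^{1/2},R\alpha)$ to $\|\rho_{S'}\|_T$. We compare this with $\bar T^{-1/2+\eta}/S'$, which suffices for all three estimates. The ratio is bounded as follows.
\begin{itemize}
\item For $r$, use $\m[\varphi_S\E]\la S^{-1+\eta}$. The ratio is $\la S^\eta\min(\alpha^{-1/2}/R,\alpha^{1/2})\le R^{-0.3}\alpha^{1/8}$.
\item The fields $e$, $B^{\rm hi}$ and the nonlinear part of $h_q$ have line size $S'^{-0.6}$. The ratio is $\la S'^{-0.09}$. (The component $h_x$ belongs to the last term.)
\item For $B^{\rm lo}$, split $\E$. The packets with $L\le S^{0.9}$ have $\m\la S^{-1}e^{-cS/R^m}$. The line size $S'^{-1/2}$ gives the ratio
\[
(S/R^m)^{1/2}e^{-cS/R^m}R^{-m\eta}\min(1,R\alpha^{1/2})\ls R^{-0.01}\min(1,R\alpha^{1/2}).
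\]
The rest of $\E$ has $\|\m\|_{L^2}\la S^{-0.39}$. With $S'\m[B^{\rm lo}]\la S'^{-0.2}$, the ratio is $\la S'^{-0.08}$.
\end{itemize}
Each ratio absorbs $S'^{C\beta}$ and is summable in $R$, $S$ and $S'$. This proves Proposition \ref{mom}. \qed

\section{Proof of Theorem \ref{main}}

\subsection{Proof of Proposition \ref{close}}

\emph{(H1) and (H2).} Use (M1) with $\Lambda=(T/\varepsilon)^\beta$, and Lemma \ref{high} for the higher frequencies. This gives (H1) for $J'$ with $C\varepsilon^{3/2}$ in place of $\varepsilon$. Estimate (M2) gives (H2) for $\kappa\ge1/T$. For $\kappa<1/T$, Bernstein's inequality and the support of $J'$ supply a factor $(\kappa T)^{3/2}$.

For general $\psi$, cut instead at $T^c$ with $c$ a small absolute constant, and take $\lambda=\Lambda^{1/2}$ in Lemma \ref{high}. This gives, with a fixed number of $x$-derivatives,
\begin{equation}\label{allmom}
\sum_RR^C\|\rho_R\|_T\ls\varepsilon T^{-0.9}\|\psi\|_{C^C}.
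\end{equation}

\emph{(H3).} On the support of $(1-\chi_R)b_1$ we have $|\omega-z_1|\gtrsim R^{-m}$. So (M3) controls this part of the source.

On the supports of $\chi_Rb_1$, $b_2$ and $b_3$, the operator $D$ is elliptic for $\gamma\sim R$. We have $D(f_R-f_R^{\rm lin})=-\mathbf Kf_R$, apart from a term $O(\varepsilon^2)$ at $t=t_0$. Invert $D$, integrate by parts in $p$, and expand the symbol in Fourier series in $q$. The source becomes a sum of averages of the products $K\rho_\psi[f_R]$, with total weight $R^C$.

The norm in (H3) is controlled by $L^1L^2$. By \eqref{linmom}, \eqref{allmom}, \eqref{prod} and Lemma \ref{slow}, all the products are $O(\varepsilon^2T^{-1.01})$ in $L^1L^2$, except those of two waves. By \eqref{prod} we may also assume that both waves are packets, of level at most $T^{0.95}$ if $i\le2$ and at most $T^{0.7}$ if $i=3$. In the averages, translations beyond $T^{0.01}$ are negligible, and shorter ones preserve these bounds on the level.

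By \eqref{wkb}, such a product has phase $\pm\Psi_a\pm\Psi_b$. Its local frequency is the sum or difference of two wave frequencies with the \emph{same} group velocity $y$. Two waves of the same branch have difference zero. If a Langmuir wave is present, then $|y|\le1/2$, and both time frequencies lie in $[1,\sqrt2]$ by Lemma \ref{lin}(d). So differences have $|\omega|<1/2$ and sums have $|\omega|\ge2$. The symbols $b_1$ and $b_2$ are supported in $0.9\le\omega\le1.5$. For $i\le2$ the products are therefore negligible, by non-stationary phase.

For $i=3$ only sums matter. Their distance from the light branch is measured by
\[
\Omega(|y|)=\omega_a(k_a)+\omega_b(k_b)-\omega_\perp(k_a+k_b).
\]
For two light waves, $\Omega\gtrsim\jp k^{-1}$ by Lemma \ref{lin}(b). Otherwise $|y|\le1/2$, $\Omega(0)=1$, and
\[
\Omega'=(|k_a|+|k_b|)'\,\big(|y|-\omega_\perp'(|k_a+k_b|)\big).
\]
At a zero of $\Omega$ we have $\omega_\perp\ge2$, so $\omega_\perp'>1/2$ and the zero is simple. The region $|\Omega|\ls T^{-1/4}$ thus has volume $O(T^{11/4})$ and lies in $|x|\sim T$. By \eqref{pt} and \eqref{pt2}, the product is $O(T^{-0.62})$ in $L^1L^2$ there. On the complement, non-stationary phase confines the spectrum to $|\omega-z_3|\gtrsim T^{-1/4}$, up to negligible terms. By \eqref{un}, that part contributes $\la T^{1/8-1}$. This proves (H3) with $C\varepsilon^2$ in place of $\varepsilon$.

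\emph{(H4).} Let $\Lambda_0$ be a large constant. For $\Lambda\le\Lambda_0T^{C\delta}$ we have $\Lambda^N\le\Lambda_0^NT$. So (H4) follows from the improved (H1) and \eqref{energy}, once $\varepsilon$ is small.

For larger $\Lambda$, take $\lambda=\Lambda^{1-1/(2N)}$ and $l=4N^2$ in Lemma \ref{high}. This gives the bound for $J'$ at once. By \eqref{energy}, it also disposes of the field generated by the nonlinear current of $K^\lambda$. For each $R$, split the remaining difference of currents smoothly into the sector $1-cR^{-2}\le|\omega|/|k|\le2$ and its complement.

On the complement, $\mathcal G$ has symbol $O(R^C/\Lambda)$, and Lemma \ref{high} applies directly. On the sector, $D$ is elliptic. As above, the current there is $R^C/\Lambda$ times averages of
\[
(K-K^\lambda)\,\rho_\psi[f_R]+K^\lambda\rho_\psi[f_R-f_R^\lambda].
\]
In the second product only frequencies $\sim\Lambda$ of the moment matter, since $K^\lambda$ decays rapidly beyond frequency $\lambda$. Both $K^\lambda$ and $\sum R^C|\rho_\psi[f_R]|$ are $O(T^{-0.58})$ in $L^2L^\infty$. This pays for the factor $T^{1/2}$ in \eqref{energy}. In total
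\[
\|P_\Lambda\mathcal GJ'\|_T+\Lambda^{-1}\|P_\Lambda J'\|_T\ls T^{C\delta}\Lambda^{-0.4}\cdot\varepsilon T^{10}\Lambda^{-N},
\]
which gives (H4) if $\Lambda_0$ is large. \qed

\subsection{Conclusion}

Start the iteration with the source that equals $J_{\rm in}$ before $t_0$ and, after $t_0$, the moments of the freely transported function $(F_0-\mu)-f^{\rm lin}(t_0)$. It is admissible, by the estimates above with $h=0$. So all iterates are admissible.

On a bounded time interval, \eqref{energy} bounds the $L^2$ difference of two fields by the time integral of the difference of their sources. The weighted $L^2$ estimate for the Vlasov equation bounds the difference of the next sources by the time integral of the difference of the fields. The iterates therefore converge in $L^\infty_{\rm loc}L^2$. The limit is admissible and is a fixed point. By (H4) it is a classical solution of \eqref{rVM}.

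Lemma \ref{slow} and \eqref{un} give $\|K\|_{L^2L^\infty}\ls\varepsilon T^{-0.58}$. By Maxwell's equations, \eqref{linmom} and \eqref{allmom}, the same bound holds for $\partial_tK$. This gives the pointwise bound. The $L^4$ bound is \eqref{un} for $u$, and follows by interpolation for $e$ and $B^s$.

By Lemma \ref{flow}(a), the oscillation-center momentum converges. The bounds on $r$, $r_*$, $e$, $B^s$ and the nonlinear terms show that it does so at the rate $t^{-0.9}$, uniformly in $R$. It differs from $P(t)$ by $O(t^{-0.58})$. If $P_\infty\neq0$, the trajectory eventually lies in $|x|\gtrsim t$. There $\m[h_q]\ls t^{-1-\eta'}$ by Lemma \ref{nf}, so $X(t)-tv(P_\infty)$ converges. \qed

\section{Appendix: Computations Related to $D_\parallel$ and $D_\perp$}

We prove Lemma \ref{lin}. In the variable $v$, the measure $d\varpi$ has density $-\mu'\gamma^5\sim(1-|v|)^{m/2-1}$. So its marginal $a(s)$ in $s=v_1$ is even, positive on $(-1,1)$, and comparable to $(1-|s|)^{m/2}$, with the corresponding bounds on derivatives. The marginal $b(s)$ of $v_2^2\,d\varpi$ has the same properties and vanishes one order faster. Their Cauchy transforms have at least $m/2-2$ continuous derivatives up to the real axis.

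For $s=\omega/|k|\in(-1,1)$, the Plemelj formula gives
\[
\operatorname{Im}D_\parallel=\pi s\,a(s)/|k|^2,\qquad\operatorname{Im}\mathsf M=-\pi s\,b(s).
\]
At $\omega=0$ we have $D_\parallel=1+|k|^{-2}\int d\varpi$ and $D_\perp=|k|^2$. For $z=|k|^2/\omega^2\le1$,
\[
D_\parallel=1-\frac{A_\parallel(z)}{\omega^2},\qquad A_\parallel=\int\frac{v_1^2\,d\varpi}{1-zv_1^2},\qquad\mathsf M=\int\frac{v_2^2\,d\varpi}{1-zv_1^2}.
\]
Both $A_\parallel$ and $\mathsf M$ increase from the value $1$ at $z=0$. Also $\mathsf M\le3/2$, because $v_2^2+v_3^2\le|v|^2(1-v_1^2)$. This proves (a).

The zeros are the curves $\omega^2=A(z)$, $|k|^2=zA(z)$, with $A=A_\parallel$ or $A=\mathsf M/(1-z)$. In particular $\kappa_0^2=A_\parallel(1)$. With $l=A'/A$, the group velocity $y$ satisfies
\[
\frac1y=\sqrt z+\frac1{\sqrt z\,l}.
\]
It has positive derivative exactly when $2l'+l/z>l^2$. By Cauchy--Schwarz, the logarithmic derivatives of $A_\parallel$ and of $\mathsf M$ each satisfy $l'\ge l^2$, and so does that of $1/(1-z)$. A sum of two such functions satisfies $2l'\ge l^2$. So both branches are strictly convex. Near $k=0$ we have $y\sim|k|$, and $\omega_\perp''\sim|k|^{-3}$ at infinity. This proves (b).

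Condition \eqref{cool} says that $A_\parallel'(1)<1$. Hence $A_\parallel(1)<2$, and $\omega_\parallel'(\kappa_0)=l/(1+l)<1/2$. Since $\mathsf M$ increases, $\omega_\perp'\ge\sqrt z$. So $\omega_\perp'\le1/2$ forces $\omega_\perp^2\le\frac32\cdot\frac43=2$. This proves (d), once $\kappa_1$ is close to $\kappa_0$.

Part (c) is the Malgrange preparation theorem at the simple zero $\omega=|k|=\kappa_0$, in finite regularity. Extend $D_\parallel$ to complex $\omega$ by its Taylor polynomial of order about $m/4$ in $\operatorname{Im}\omega$. The implicit function theorem gives a zero $z_1(k)$. Integrating along the segment from $z_1$ to a real $\omega$ gives
\[
D_\parallel=c_1(\omega-z_1)+c_2(\omega-\bar z_1),
\]
where $c_1\ne0$ and $c_2$ vanishes to order about $m/4$ in $\operatorname{Im}z_1$. Hence $\tilde D=D_\parallel/(\omega-z_1)$ is $C^{2M}$, and it is close to $\partial_\omega D_\parallel>0$. Writing $z_1=\omega_\parallel-i\Gamma$ and setting $\omega=\omega_\parallel$, we find
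\[
\Gamma=\operatorname{Im}D_\parallel(\omega_\parallel,k)/\operatorname{Re}\tilde D .
\]
Since $1-\omega_\parallel/|k|\sim|k|-\kappa_0$, the Plemelj formula gives the bounds on $\Gamma$. \qed

\end{document}
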